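\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A supercritical equation in non-simply connected domains]
{Positive solutions of a supercritical elliptic equation in non-simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topology of the domain alone produces positive solutions of the Dirichlet problem for
$$-\Delta u+u=u^{p-1}$$
in large domains, up to the second critical exponent. Let $\Omega\subset\R^N$, $N\ge3$, be any smooth bounded domain which is not simply connected. For all but finitely many $p$ with $\frac{2N}{N-2}\le p<\frac{2(N-1)}{N-3}$, and for every sufficiently large $R$, the problem in $R\Omega$ has at least $cR$ positive solutions. There is no upper bound on $p$ if $N=3$, and the upper bound is sharp if $N\ge4$. No symmetry, nondegeneracy or nonresonance condition is imposed on $\Omega$ or on $R$.
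\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Dirichlet problem
\begin{equation}\label{P}
\left\{\begin{aligned}
-\Delta u+u&=u^{p-1}&&\text{in }\Omega_R,\\
u&>0&&\text{in }\Omega_R,\\
u&=0&&\text{on }\partial\Omega_R,
\end{aligned}\right.
\end{equation}
where $\Omega\subset\R^N$ is a smooth bounded domain, $N\ge3$, $\Omega_R:=R\Omega$, and $p\ge2^*:=2N/(N-2)$. By scaling, this is the Dirichlet problem for $-\Delta u+R^2u=u^{p-1}$ in the fixed domain $\Omega$. When $p>2^*$ the energy is not finite on $H^1_0$, and solvability depends on the shape of $\Omega$. The Pohozaev identity excludes solutions in star-shaped domains for every $R$, whereas an annulus carries a radial solution for every $p$.

The basic question is whether topology, without symmetry, is enough to give a solution. For $-\Delta u=u^{2^*-1}$, Bahri and Coron \cite{BC} proved that it is. Rabinowitz asked whether the same holds for supercritical exponents, see \cite{Br}. Passaseo \cite{Pa} showed that it does not if $N\ge4$ and $p$ is at least the second critical exponent
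$$
2^*_1:=\frac{2(N-1)}{N-3}\qquad(2_1^*:=\infty\text{ if }N=3).
$$
His counterexample is a solid torus, and it also applies to \eqref{P}. It gives no information on the range $2^*<p<2^*_1$.

The available supercritical existence results are of three kinds. Those of the first kind use symmetry. Boscaggin, Colasuonno, Noris and Weth \cite{BCNW} found nonradial solutions of \eqref{P} in annuli by working in a cone of symmetric and monotone functions; see also \cite{CM}, and \cite{BKP} for expanding annuli. For large $R$, solutions concentrating on orbits of a rotation group were constructed in \cite{AMN,DY}. In results of the second kind, $p$ is close to $2^*$, as in \cite{dPFM}, or to $2^*_1$. In the latter case del Pino, Musso and Pacard \cite{dPMP} obtained solutions of $-\Delta u=u^{p-1}$ concentrating along a nondegenerate closed geodesic of $\partial\Omega$ with negative inner normal curvature, for $p$ away from a set of resonances. Results of the third kind concern special shapes, such as domains with a small round hole \cite{dPW} or thin tubes \cite{PPS}. For subcritical $p$ and large $R$, the effect of the topology of a general domain on \eqref{P} has been known since the work of Benci and Cerami \cite{BeCe}. We know of no published counterpart for a fixed supercritical exponent.

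Our main result provides one.

\begin{theorem}\label{thm:main}
For every $N\ge3$ there is a finite, possibly empty, set $\mathcal E_N$ with the following property. Let $p\in[2^*,2_1^*)\setminus\mathcal E_N$, and let $\Omega\subset\R^N$ be a smooth bounded domain which is not simply connected. Then there are $R_0,c>0$ such that, for every $R\ge R_0$, problem \eqref{P} has at least $cR$ classical solutions.

Moreover, given $\varrho>0$, one can choose $R_0$, $c$ and a constant $C$ so that each of these solutions satisfies $u\le Ce^{-\dist(\cdot,\Sigma)/2}$, where $\Sigma$ is a noncontractible loop in $\Omega_R$ whose length is at most $1+\varrho$ times the infimum of such lengths.
\end{theorem}

A domain in $\R^3$ with a boundary component of positive genus has nonzero first Betti number. We therefore obtain the following.

\begin{corollary}
Let $\Omega\subset\R^3$ be a smooth bounded domain with a boundary component which is not a topological sphere. For every $p\ge6$ outside the finite set $\mathcal E_3$, problem \eqref{P} is solvable for all large $R$.
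\end{corollary}

The upper bound on $p$ cannot be improved, as Passaseo's argument shows.

\begin{proposition}\label{prop:sharp}
Let $N\ge4$, $p\ge2_1^*$ and $\Omega=\{(z',z'')\in\R^2\times\R^{N-2}:(|z'|-2)^2+|z''|^2<1\}$. Then \eqref{P} has no solution, for any $R>0$.
\end{proposition}

So, apart from finitely many exponents, a nontrivial fundamental group forces the solvability of \eqref{P} for large $R$ exactly when $p<2_1^*$. The set $\mathcal E_N$ consists of the exponents for which a certain branch of periodic solutions has constant period. We know of no such exponent, but we have not proved that there is none. The theorem does not cover small $R$, the pure power equation, or noncontractible domains which are simply connected.

We now describe the proof. The solutions concentrate near a shortest noncontractible loop of $\overline{\Omega_R}$. Concentration along curves is usually obtained by placing the ground state of $\R^{N-1}$ on a smooth nondegenerate geodesic. This approach requires accurate expansions, and the exclusion of resonant values of the parameter \cite{dPKW,MM,DWY}. In a general domain, however, a shortest loop solves an obstacle problem. It is only $C^{1,1}$, its contact set with the boundary may be complicated, and it need not be isolated.

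We use instead the periodic solutions of Dancer \cite{Da}, which have also served as ends of entire solutions \cite{Ma}. Their linearization has no resonant mode. Pinning them at the vertices of a closed polygon reduces \eqref{P} to a problem whose dimension is of order $R$. We never expand the reduced energy to the order of the boundary interaction. Its gradient is a balance of forces, in the spirit of the flux formula for surfaces of constant mean curvature \cite{KKS}, and the force exerted by the boundary points inwards. The key step, Lemma~\ref{le:key}, turns this sign into a priori estimates on a whole neighbourhood of the set of shortest loops. A critical point is then found by minimization or by a descent flow.

Section~\ref{sec2} contains the preliminary material and the reduction. In Section~\ref{sec3} we prove Theorem~\ref{thm:main}, except for the finiteness of $\mathcal E_N$. That is proved in Section~\ref{sec4}, together with Proposition~\ref{prop:sharp}.

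\section{Preliminary results}\label{sec2}

We write $n:=N-1$, $q:=p-1$, $q^*:=2_1^*-1$ and $f(s):=s_+^q$. Points of $\R^N$ are denoted by $z=(y,t)\in\R^n\times\R$.

\subsection{Shortest loops}
Short loops in $\overline\Omega$ are contractible. After a dilation we may thus assume that the infimum of the lengths of noncontractible loops in $\overline\Omega$ is $1$. Let $\mathcal G$ be the set of noncontractible $1$-Lipschitz maps $\R/\Z\to\overline\Omega$. It is nonempty by the Arzel\`a--Ascoli theorem, and its elements have unit speed. Let $d_\Omega$ be the signed distance to $\partial\Omega$, positive in $\Omega$. The next lemma is standard, cf.\ \cite{ABB}.

\begin{lemma}\label{le:loops}
There is $C>0$ such that every $\Gamma\in\mathcal G$ satisfies
$$
|\Gamma'(s)-\Gamma'(s')|\le C|s-s'|,\qquad |s-s'|\le C|\Gamma(s)-\Gamma(s')|\qquad\text{for }|s-s'|\le\tfrac12,
$$
and $|\Gamma'\cdot\nabla d_\Omega(\Gamma)|\le C\sqrt{d_\Omega(\Gamma)}$ wherever $d_\Omega(\Gamma)\le1/C$. Every sequence of noncontractible loops $\R/\Z\to\overline\Omega$ with Lipschitz constants tending to $1$ has a subsequence converging in $H^1$ to an element of $\mathcal G$.
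\end{lemma}

\begin{proof}
An arc of $\Gamma$ of length $h\le1/2$ is a shortest path in $\overline\Omega$. Indeed, a shortcut would split $\Gamma$ into two loops of length less than $1$, one of them noncontractible. The segment between two nearby points $z,z'\in\overline\Omega$ stays within $C|z-z'|^2$ of $\overline\Omega$. Projecting it onto $\overline\Omega$ gives a path of length at most $|z-z'|+C|z-z'|^3$. With a larger $C$, this bounds the intrinsic distance of any two points. The second inequality follows, as does $|\Gamma(s+h)-\Gamma(s)|\ge h-Ch^3$. By the parallelogram law, for small $h$,
$$
|\Gamma(s+h)+\Gamma(s-h)-2\Gamma(s)|^2\le4h^2-|\Gamma(s+h)-\Gamma(s-h)|^2\le Ch^4,
$$
which gives the first inequality. The third is the inequality $|g'|^2\le2\|g''\|_\infty g$ for nonnegative functions, applied to a smooth truncation of $d_\Omega$ along $\Gamma$. Finally, a sequence as in the statement subconverges uniformly and weakly in $H^1$ to some $\Gamma\in\mathcal G$. The convergence is strong because $\|\Gamma'\|_{L^2}=1$.
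\end{proof}

\subsection{Periodic solutions and their flux}\label{ss:per}
Let $1<q<q^*$. We recall some classical facts \cite{GNN,Kw,CGNT}. The equation $-\Delta w+w=w^q$ has a unique positive radial solution in $\R^n$ which decays at infinity. It is radially decreasing and comparable to $(1+|y|)^{-(n-1)/2}e^{-|y|}$. The operator
$$
L:=-\Delta_y+1-qw^{q-1}
$$
has exactly one negative eigenvalue $-\mu$. This eigenvalue is simple and has a positive radial eigenfunction $\psi$, which decays exponentially faster than $w$. The kernel of $L$ is spanned by $\partial_1w,\dots,\partial_nw$, and the rest of the spectrum lies in $[\mu_1,\infty)$ for some $\mu_1>0$. We normalize $\psi$ by $\int w^{q-1}\psi^2=\int w^{q+1}$.

The following bifurcation is due to Dancer \cite{Da}. We need its dependence on $q$. For the case $n=1$ see also \cite{ABIK}.

\begin{lemma}\label{le:bif}
For small $|a|$ there are positive solutions $u_a(y,s)$ of
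$$
-\Delta_yu-\Lambda(a)u_{ss}+u=u^q,
$$
radial in $y$, even and $2\pi$-periodic in $s$, with $u_a=w+a\psi\cos s+O(a^2w)$. Every derivative of $u_a$ with respect to $(a,y,s)$ is $O(w)$. The function $\Lambda(a)=\mu+\Lambda_2a^2+O(a^4)$ is analytic. The coefficient $\Lambda_2$ is an analytic function of $q\in(1,q^*)$, and with $g:=f''(w)\psi^2$,
\begin{equation}\label{eq:twist}
8\Lambda_2\int\psi^2=2\langle g,L^{-1}g\rangle+\langle g,(L+4\mu)^{-1}g\rangle+\int f'''(w)\psi^4 .
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\R^n)$, and $L$ is inverted on radial functions.
\end{lemma}

\begin{proof}
Fix $q_0$, with ground state $w_0$, and fix $1<q'<q_0$. Let $\mathcal X$ be the space of functions $u=\sum_{m\in\Z}u_m(y)e^{ims}$, with $u_m=u_{-m}$ real, radial and continuous, normed by $\sum_m\|u_m/w_0\|_\infty$. The quotients $u/w_0$ form a Banach algebra. Hence $(u,q)\mapsto u^q=w_0^q(u/w_0)^q$ is analytic near $(w_0,q_0)$, with values in the analogous space with weight $e^{-q'|y|}$.

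The operator $(-\Delta_y+1+m^2\Lambda)^{-1}$ maps radial functions with weight $e^{-q'|y|}$ to those with weight $w_0$. It is compact, as one sees by truncating the source. It is holomorphic in $\operatorname{Re}\Lambda>0$, and its norm is $O(1/(1+m^2))$, by comparison with $w_0$. Therefore
$$
(u,\Lambda,q)\mapsto u-(-\Delta_y-\Lambda\partial_s^2+1)^{-1}u^q
$$
is analytic with values in $\mathcal X$, and its $u$-derivative is a compact perturbation of the identity. By the implicit function theorem on $s$-independent functions and by uniqueness, $w$ is analytic in $q$. So are $\mu$ and $\psi$, the eigenvalue being simple.

At $(w,\mu)$ the kernel is spanned by $\psi\cos s$, and the transversality condition reads $\int\psi^2\ne0$. The Crandall--Rabinowitz theorem \cite{CR} gives the branch. It is analytic in $(a,q)$, since it is obtained from the implicit function theorem. The shift $s\mapsto s+\pi$ changes $a$ into $-a$, so $\Lambda$ is even. As $u_a$ is comparable to $w$, the derivative bounds follow from interior Schauder estimates.

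The term of order $a^2$ in $u_a$ is $\phi_0+\phi_2\cos2s$, where $L\phi_0=(L+4\mu)\phi_2=g/4$. Testing the equation at order $a^3$ with $\psi\cos s$ gives
$\Lambda_2\int\psi^2=\int g(\phi_0+\frac12\phi_2)+\frac18\int f'''(w)\psi^4$, which is \eqref{eq:twist}.
\end{proof}

We define
\begin{equation}\label{eq:E}
\mathcal E_N:=\{p\in[2^*,2_1^*):\ \Lambda\text{ is constant}\},
\end{equation}
and we assume $p\in[2^*,2_1^*)\setminus\mathcal E_N$ until the end of Section~\ref{sec3}. Then $\Lambda'(a)\neq0$ for small $a>0$, so the period $\ell=2\pi/\sqrt{\Lambda(a)}$ can be used as a parameter. We obtain solutions
$$
W_\ell(y,t):=u_a(y,2\pi t/\ell)
$$
of $-\Delta u+u=f(u)$ in $\R^N$. We fix one period $\lambda$, corresponding to a small $a>0$, put $W:=W_\lambda$, and only consider $\ell$ near $\lambda$. By the expansion of $u_a$, the maximum of $W$ is attained exactly on $\lambda\Z e_N$, and $\nabla^2W(0)$ is negative definite. We can thus fix a radial $\zeta\in C_c^\infty(B_1)$ such that
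$$
A:=\int W\,\nabla^2\zeta\quad\text{is invertible.}
$$
For $x,v\in\R^N$ with $|v|$ near $\lambda$, let $W[x,v]$ be the image of $W_{|v|}$ under a rigid motion taking $0$ to $x$ and $|v|e_N$ to $x+v$. It is even about each point $x+jv$, so
\begin{equation}\label{eq:pin}
\int W[x,v]\,\nabla\zeta(\cdot-x-jv)=0\qquad(j\in\Z).
\end{equation}

The stress tensor
$$
S(u):=\Big(\frac12|\nabla u|^2+\frac12u^2-\frac1pu_+^p\Big)\mathrm{Id}-\nabla u\otimes\nabla u
$$
satisfies $\dv S(u)=(-\Delta u+u-f(u))\nabla u$. Let
$$
E(\ell):=\Big(\frac12-\frac1p\Big)\int_{\R^n\times(0,\ell)}W_\ell^p
$$
be the energy of one period. Rescaling $t$ and using the equation, one finds $E'(\ell)=\int_{\R^n}S_{NN}(W_\ell)\,dy$, for any $t$. This is close to $(\frac12-\frac1p)\int w^p$, so $E'>0$. Fix a smooth nondecreasing function $h$ with $h=0$ on $(-\infty,-1]$ and $h=1$ on $[1,\infty)$. By the divergence theorem and axial symmetry,
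\begin{equation}\label{eq:flux}
\int S(W[x,v])\,\nabla\big[h((z-z_0)\cdot\omega)\big]\,dz=T(v):=E'(|v|)\frac v{|v|}
\end{equation}
for all $z_0,\omega\in\R^N$ with $\omega\cdot v>0$.

\subsection{The linear problem along a line}
Let $\mathcal L:=-\Delta+1-f'(W)$. We pin $W$ at every $M$-th maximum. The next lemma says that, for large $M$, the flux between two consecutive pins is almost determined by these two pins. The use of exponential weights and geometric Jacobi fields is familiar from the theory of Delaunay ends \cite{MPU}.

\begin{lemma}\label{le:lin}
If $W$ is close enough to $w$, then $E''(\lambda)\ne0$, and there is $C>0$ such that the following holds for all large integers $M$. Let $\zeta_j:=\zeta(\cdot-jM\lambda e_N)$, let $(c_j)_{j\in\Z}$ be a bounded sequence in $\R^N$, and let $\phi$ be a solution of polynomial growth of
$$
\mathcal L\phi=\sum_jc_j\cdot\nabla\zeta_j\quad\text{in }\R^N.
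$$
Put $\xi_j:=A^{-1}\int\phi\nabla\zeta_j$.
\begin{itemize}
\item[(i)] If $\xi_j=0$ for all $j$, then $\phi=0$ and $c_j=0$ for all $j$.
\item[(ii)] If $\xi_0=\xi_1=0$ and $|\xi_{j+1}-2\xi_j+\xi_{j-1}|\le M$ for all $j$, then
$$
\Big|\int\big(S'(W)\phi\big)\nabla\big[h(t-M\lambda/2)\big]\,dz\Big|\le\frac CM .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Fix $0<\gamma<\sqrt{\mu_1}$. By the Fourier transform in $t$ and the spectral theorem, $L-\partial_t^2$ is an isomorphism $e^{\pm\gamma t}H^2(\R^N)\to e^{\pm\gamma t}L^2(\R^N)$. Hence it maps $Y:=\cosh(\gamma t)H^2$ onto $\cosh(\gamma t)L^2$. Its kernel in $Y$ is spanned by $\psi\cos\sqrt\mu t$, $\psi\sin\sqrt\mu t$, $\partial_iw$ and $t\partial_iw$, so it has dimension $2N$. Since $\|f'(W)-f'(w)\|_\infty$ is small, $\mathcal L$ also has bounded inverses $G^\pm$ on $e^{\pm\gamma t}L^2$, and a $2N$-dimensional kernel in $Y$.

This kernel contains
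$$
K[\dot x,\dot v]:=\frac d{ds}\Big|_{s=0}W[s\dot x,\lambda e_N+s\dot v],\qquad \dot x,\dot v\in\R^N .
$$
Differentiating \eqref{eq:pin} gives
\begin{equation}\label{eq:K}
A^{-1}\int K[\dot x,\dot v]\,\nabla\zeta_j=\dot x+jM\dot v .
\end{equation}
So $K$ is injective, and these functions fill the kernel. We call $\dot v$ the slope of $K[\dot x,\dot v]$. We call $\int(S'(W)\phi)\nabla[h(t-t_0)]$ the flux of a function $\phi$ at $t_0$. By \eqref{eq:flux}, the flux of $K[\dot x,\dot v]$ is $T'(\lambda e_N)\dot v$.

Let $g=c\cdot\nabla\zeta$. Then $G^+g-G^-g$ lies in the kernel, and its slope is $\mathsf Bc$ for some matrix $\mathsf B$. Since $\dv(S'(W)\phi)=(\mathcal L\phi)\nabla W$, the flux of $G^+g$ jumps by $\int g\nabla W=-Ac$ across the support of $g$. Moreover $G^+g$ decays as $t\to-\infty$, and $G^-g$ decays as $t\to+\infty$. Hence
$$
T'(\lambda e_N)\,\mathsf B=-A .
$$
So both matrices on the left are invertible. In particular $E''(\lambda)\neq0$.

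Now let $\phi$ be as in the statement, $g_j:=c_j\cdot\nabla\zeta_j$ and $\|c\|:=\sup|c_j|$. The formula $\phi=(-\Delta+1)^{-1}(f'(W)\phi+\sum g_j)$ shows that $\phi$ decays exponentially in $y$, with polynomial growth in $t$. Thus $\phi\in Y$. For each $i$ we can therefore write
$$
\phi=K_i+\sum_{j>i}G^+g_j+\sum_{j\le i}G^-g_j,
$$
with $K_i$ in the kernel, of slope $\dot v_i$. By periodicity, $\dot v_i-\dot v_{i-1}=\mathsf Bc_i$, and the $H^2$ norm of $G^\pm g_j$ on $\{|t-t_0|<1\}$ is at most $C|c_j|e^{\pm\gamma(t_0-jM\lambda)}$. Together with \eqref{eq:K} this gives $\xi_{i+1}-\xi_i=M\dot v_i+O(\|c\|)$, and hence
$$
M|\mathsf Bc_i|\le|\xi_{i+1}-2\xi_i+\xi_{i-1}|+C\|c\|,
$$
with $C$ independent of $M$. Let $M$ be large. In case (i) we get $c=0$, and then $\phi=0$ by \eqref{eq:K}. In case (ii) we get $\|c\|\le C$, so $|\dot v_0|\le C/M$. The flux of $\phi$ at $M\lambda/2$ is $T'(\lambda e_N)\dot v_0+O(e^{-\gamma M\lambda/2})$, and (ii) follows.
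\end{proof}

From now on $W$ is fixed as in Lemma~\ref{le:lin}.

\subsection{Admissible chains}
We use five parameters, chosen in this order: a small $\varepsilon>0$, a large integer $M$, a small $\theta\le\varepsilon$, a small $\delta\le\theta^2$, and a large $R$. Each is taken small or large enough in terms of the preceding ones. Constants $C,c$, and those implied by $O(\cdot)$, do not depend on these parameters. Constants $C_M,c_M$ may depend on $M$. Let $d$ be the signed distance to $\partial\Omega_R$ and $\nu:=\nabla d$. On $\{|d|<cR\}$ the function $d$ is smooth and $|\nabla\nu|\le C/R$. Put
$$
\eta:=\tfrac14\min\{1,q-1\},\qquad D:=\frac{\log R}{4(1+\eta)},\qquad\rho:=(\log R)^2,
$$
so that $e^{-(1+\eta)D}=R^{-1/4}$. Let $k$ be any integer with
\begin{equation}\label{eq:k}
\ell_*:=\frac R{Mk}\in[\lambda,\lambda+\delta],
\end{equation}
and let $m:=\lfloor\theta^2k\rfloor$. All estimates below are uniform in $k$.

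A \emph{chain} is a family $x=(x_j)_{j\in\Z/k\Z}$ of points of $\Omega_R$, its \emph{nodes}. We set
$$
v_j:=\frac{x_{j+1}-x_j}M,\quad \ell_j:=|v_j|,\quad\tau_j:=\frac{v_j}{\ell_j},\quad
\bar\ell:=\frac1k\sum_j\ell_j,\quad \bar v_j:=\frac1m\sum_{i=0}^{m-1}v_{j+i},
$$
$$
\kappa:=R^{-1/4}+\max_j|v_{j+1}-v_j|,\qquad r(z):=\min_j|z-x_j| .
$$
Let $\mathcal A$ be the compact set of chains which satisfy, for all $j$,
\begin{gather}
\bar\ell\le\ell_*+\delta,\qquad|v_j-\bar v_j|\le\theta,\qquad d(x_j)\ge D,\label{eq:con}\\
|\ell_j-\bar\ell|\le\delta^2,\label{eq:con2}
\end{gather}
and whose closed polygon is noncontractible in $\Omega_R$.

\begin{lemma}\label{le:chain}
For $x\in\mathcal A$ there is $\Gamma\in\mathcal G$ such that, with $\omega_j:=\Gamma'(j/k)$:
\begin{itemize}
\item[(i)] $|v_j-\ell_*\omega_j|\le\theta^2$ for all but at most $\theta^4k$ indices;
\item[(ii)] $|\bar v_j-\ell_*\omega_j|\le C\theta^2$ and $|v_j-\ell_*\omega_j|\le2\theta$ for all $j$, and $\kappa\le3\theta$;
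\item[(iii)] $|x_i-x_j|\ge cM|i-j|$ if $|i-j|\le k/2$;
\item[(iv)] $|\omega_j\cdot\nu(x_j)|\le C\theta^2$ if $d(x_j)\le\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
The piecewise linear loop with value $x_j/R$ at $j/k$ has derivative $v_j/\ell_*$, of length at most $1+C\delta$. By Lemma~\ref{le:loops} it is as close as we wish in $H^1$ to some $\Gamma\in\mathcal G$, if $\delta$ is small. This gives (i) and $|x_j/R-\Gamma(j/k)|\le\theta^4$. The latter implies (iv), and also the first bound in (ii), because $\bar v_j=(x_{j+m}-x_j)/(Mm)$. The rest of (ii) follows from \eqref{eq:con} and $|\bar v_{j+1}-\bar v_j|\le C/m$. By (ii), $x_i-x_j=R(\Gamma(i/k)-\Gamma(j/k))+O(\theta M|i-j|)$, and Lemma~\ref{le:loops} gives (iii).
\end{proof}

\subsection{The reduced functional}
The next proposition contains everything that Section~\ref{sec3} needs about the differential equation. One may think of $F_j$ as the force transmitted from $x_{j+1}$ to $x_j$, and of $b_j$ as the force exerted on $x_j$ by the boundary.

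\begin{proposition}\label{prop:red}
There is a $C^1$ function $J$ on a neighbourhood of $\mathcal A$ with the following properties at every $x\in\mathcal A$.
\begin{itemize}
\item[(i)] If $\nabla J(x)=0$, then \eqref{P} has a classical solution $u$ with $u\le C_Me^{-r/2}$ and $|u-W[x_j,v_j]|\le C_M\theta(1+|z-x_j|)^2$ in $\Omega_R$, for all $j$.
\item[(ii)] $|J(x)-M\sum_jE(\ell_j)|\le C_Mk\kappa$.
\item[(iii)] $\nabla_{x_j}J=F_{j-1}-F_j-b_j$, with vectors $F_j,b_j$ such that
$$
|F_j-T(v_j)|\le\varepsilon\kappa,\qquad|b_j-\beta_j\nu(x_j)|\le R^{-1/2}\beta_j+R^{-3}.
$$
Here $\beta_j\ge0$, and $\beta_j=0$ if $d(x_j)>\rho$.
\item[(iv)] If $d(x_j)\le D+1$, then $\sum_{|i-j|\le D}\beta_i\ge e^{-(2+\eta)D}$.
\end{itemize}
\end{proposition}

\begin{proof}
We write $W^j:=W[x_j,v_j]$, $\zeta_j:=\zeta(\cdot-x_j)$ and $\sigma:=1-\eta\ge3/4$. Let $\Phi$ be the fundamental solution of $-\Delta+1$, and let $G$ be the inverse of $-\Delta+1$ in $\Omega_R$ with Dirichlet condition. Local elliptic estimates hold up to $\partial\Omega_R$, uniformly in $R$.

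\emph{Step 1: an approximate solution.}
Fix a nonnegative $\vartheta\in C_c^\infty(\R)$ with $\sum_{j\in\Z}\vartheta(\cdot-j)=1$. For $z_0,v\in\R^N$ with $|v|$ near $\lambda$, put
$$
g[z_0,v](z):=f(W[z_0,v](z))\,\vartheta\Big(\frac{(z-z_0)\cdot v}{M|v|^2}\Big).
$$
Since $q>1$, this function and its first derivatives in $(z_0,v)$ are bounded by $C_Me^{-|z-z_0|}$. Define
$$
g:=\sum_jg[x_j,v_j],\qquad U:=\Phi*g,\qquad\bar u:=Gg,\qquad H:=U-\bar u .
$$
By Lemma~\ref{le:chain}(iii), $g$, $U$, $\nabla U$, $\bar u$ and $\nabla\bar u$ are bounded by $C_Me^{-\sigma r}$. We have $-\Delta H+H=0$ and $r+d\ge D$ in $\Omega_R$, so $0\le H\le C_Me^{-\sigma D}$. Comparison with the radial solution in $B_{d(z)}(z)$ improves this to
\begin{equation}\label{eq:H}
H+|\nabla H|\le C_Me^{-\sigma(D+d)}\quad\text{in }\Omega_R .
\end{equation}

Label any given node as $x_0$, and let $x_j':=x_0+jMv_0$. Then $f(W^0)=\sum_{j\in\Z}g[x_j',v_0]$ and $|x_j-x_j'|+|v_j-v_0|\le C_M\kappa j^2$. Thus
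$$
|g[x_j,v_j]-g[x_j',v_0]|\le C_M\kappa j^2\big(e^{-|z-x_j|}+e^{-|z-x_j'|}\big).
$$
This follows from the mean value theorem if $\kappa j^2$ is small, and is trivial otherwise. Note that $\kappa j^2\ge1$ for $|j|\ge k/2$. We sum over $j$ and use Lemma~\ref{le:chain}(iii). With $r'(z):=\min_j|z-x'_j|$, we get
\begin{equation}\label{eq:g}
|g-f(W^0)|\le C_M\kappa(1+|z-x_0|)^2e^{-\min\{r,r'\}/2}.
\end{equation}
Since $W^0=\Phi*f(W^0)$, it follows that
\begin{equation}\label{eq:U}
|U-W^0|+|\nabla(U-W^0)|\le C_M\kappa(1+|z-x_0|)^2 .
\end{equation}
We claim that
\begin{equation}\label{eq:err}
\|f(\bar u)-g\|_{L^\infty(\Omega_R)}+\max_j\Big|\int\bar u\nabla\zeta_j\Big|\le C_M\kappa .
\end{equation}
The second term is controlled by \eqref{eq:pin}, \eqref{eq:H} and \eqref{eq:U}. For the first, \eqref{eq:H} gives
$$
|f(U)-f(\bar u)|\le C_Me^{-\sigma(D+d+(q-1)r)}\le C_Me^{-\sigma(1+4\eta)D}\le C_M\kappa .
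$$
It remains to bound $f(U)-g$ at a point $z$, and we may assume that $x_0$ is the nearest node. If $r\ge\kappa^{-1/3}$, both terms are at most $C_M\kappa$. Otherwise $r'\ge r-1$, because $|x_j-x_j'|\le1$ whenever $|x_j'-x_0|\le2r$. Then $U+W^0\le C_Me^{-\sigma r}$, and \eqref{eq:g} and \eqref{eq:U} give the claim.

\emph{Step 2: the pinned problem.}
We look for $(u,c)\in C(\overline{\Omega_R})\times(\R^N)^k$ with
\begin{equation}\label{eq:aux}
u=G\Big(f(u)+\sum_jc_j\cdot\nabla\zeta_j\Big),\qquad\int u\nabla\zeta_j=0\quad\text{for all }j,
\end{equation}
using maximum norms on both factors. The linearization at $(\bar u,0)$ is a compact perturbation of the identity. We claim that it has an inverse of norm at most $C_M$.

If not, there are a sequence of chains, with $M$ fixed, $\theta,\delta\to0$ and $R\to\infty$, and pairs $(\phi,c)$ of norm one whose images tend to zero. We have $\|G\|\le1$, and $f'(\bar u)\le1/2$ where $r\ge C_M$. So there is a node, say $x_0$, such that $|c_0|+\sup_{B_{C_M}(x_0)}|\phi|$ stays away from zero. After a rigid motion, $x_0=0$ and $\tau_0=e_N$. Then the domains exhaust $\R^N$, $x_j\to jM\lambda e_N$, and $\bar u\to W$ locally. By Lemma~\ref{le:chain}(iii), no other nodes stay bounded. A subsequence of $(\phi,c)$ converges locally to a nonzero bounded pair which contradicts Lemma~\ref{le:lin}(i).

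By \eqref{eq:err} and the contraction principle, \eqref{eq:aux} has a unique solution in a ball of radius $c_M$ around $(\bar u,0)$. Using the equation once more,
\begin{equation}\label{eq:phi}
\|u-\bar u\|_{C^1(\overline{\Omega_R})}+\max_j|c_j|\le C_M\kappa .
\end{equation}
By the implicit function theorem, $(u,c)$ is a $C^1$ function of $x$ near $\mathcal A$. Since $u$ is bounded away from zero on the balls $B_1(x_j)$, the source in \eqref{eq:aux} is nonnegative. Hence $-\Delta u+u\ge0$ and $u>0$. Fix $\sigma'\in(\sigma,1)$. Where $r\ge C_M$ we have $u^{q-1}\le1-\sigma'^2$, and comparison with $C_M\sum_je^{-\sigma'|z-x_j|}$ gives
\begin{equation}\label{eq:decay}
u+|\nabla u|\le C_Me^{-\sigma r}.
\end{equation}

We define
$$
J(x):=\int_{\Omega_R}\Big(\frac12|\nabla u|^2+\frac12u^2-\frac1pu^p\Big).
$$
Let $\dot u$ be the derivative of $u$ in the direction $(\xi_j)$. The constraints give $\int\dot u\nabla\zeta_j=A_j\xi_j$, where $A_j:=\int u\nabla^2\zeta_j$. Therefore
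\begin{equation}\label{eq:grad}
\nabla_{x_j}J=A_jc_j .
\end{equation}
The matrix $A_j$ is close to an orthogonal conjugate of $A$, so it is invertible. Thus $c=0$ at a critical point. With \eqref{eq:H}, \eqref{eq:U}, \eqref{eq:phi} and \eqref{eq:decay}, this proves (i).

Testing \eqref{eq:aux} with $u$ gives $J=(\frac12-\frac1p)\int uf(u)$. We have $|f(u)-g|\le C_M\kappa$ and $\int u\le C_Mk$. By \eqref{eq:H}, \eqref{eq:U} and \eqref{eq:phi}, $\int_{\Omega_R}u\,g[x_j,v_j]$ differs by at most $C_M\kappa$ from
$$
\int_{\R^N}W^jg[x_j,v_j]=M\int_{\R^n\times(0,\ell_j)}W_{\ell_j}^p .
$$
This proves (ii).

\emph{Step 3: the balance of forces.}
Let $\chi$ be a standard cutoff function, supported in $B_\rho$ and equal to $1$ on $B_{\rho/2}$. Put
$$
h_j(z):=h\Big(\Big(z-\frac{x_j+x_{j+1}}2\Big)\cdot\omega_j\Big),\qquad
\chi_j:=(h_{j-1}-h_j)\,\chi(\cdot-x_j),
$$
$$
F_j:=\int_{\Omega_R\cap B_{\rho/4}(x_j)}S(u)\nabla h_j,\qquad
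\beta_j:=\frac12\int_{\partial\Omega_R}\chi_j|\nabla u|^2 .
$$
We have $|\omega_j-\omega_{j-1}|\le C/k$. By Lemma~\ref{le:chain}, the nodes in $B_{2\rho}(x_j)$ lie in a double cone with vertex $x_j$, axis $\omega_j$ and opening $O(\theta)$. Consequently $\chi_j\ge0$, $\chi_j=1$ on $B_1(x_j)$, and $\chi_j=0$ on $B_1(x_i)$ for $i\ne j$. The supports of $\chi_j$ and $\nabla h_j$ lie in the slab $\{|(z-x_j)\cdot\omega_j|\le M\lambda\}$. In this slab $r\ge\frac9{10}|z-x_j|-C_M$ for $|z-x_j|\le\rho$, and so
\begin{equation}\label{eq:slab}
W^j+|\nabla W^j|\le C_Me^{-\frac23|z-x_j|},\qquad
u+|\nabla u|\le C_Me^{-\frac23|z-x_j|}\quad\text{if }|z-x_j|\le\rho .
\end{equation}

Now we integrate $\chi_j\dv S(u)$ over $\Omega_R$. By \eqref{eq:aux} the result is $\int(c_j\cdot\nabla\zeta_j)\nabla u=-A_jc_j$. On $\partial\Omega_R$ the outer normal is $-\nu$, and $S(u)\nu=-\frac12|\nabla u|^2\nu$. Integrating by parts and using \eqref{eq:grad}, we find
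$$
\nabla_{x_j}J=\int_{\Omega_R}S(u)\nabla\chi_j-\frac12\int_{\partial\Omega_R}\chi_j|\nabla u|^2\nu .
$$
By \eqref{eq:slab}, the first integral differs from $F_{j-1}-F_j$ by at most $C_Me^{-c\rho}\le R^{-3}$. In the second, $|\nu-\nu(x_j)|\le C\rho/R$. This proves (iii), except for the estimate of $F_j$.

\emph{Step 4: the estimate of $F_j$.}
Choose $M$ so that $C/M<\varepsilon$ in Lemma~\ref{le:lin}(ii). Suppose that $|F_0-T(v_0)|>\varepsilon\kappa$ along a sequence of chains normalized as in Step 2. Let
$$
\phi:=(u+H-W^0)/\kappa .
$$
By \eqref{eq:U} and \eqref{eq:phi}, $|\phi|+|\nabla\phi|\le C_M(1+|z|)^2$ in $\Omega_R$. Also $H/\kappa\to0$ locally. Passing to a subsequence, $c_j/\kappa$ and $(x_j-x_j')/\kappa$ converge for each $j$, and $\phi$ converges in $C^1_{\rm loc}$ to a solution $\phi_\infty$ of the equation in Lemma~\ref{le:lin}. By \eqref{eq:pin}, the constraints in \eqref{eq:aux} read
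$$
\kappa\int\phi\nabla\zeta_j-A(x_j-x_j')=o(\kappa).
$$
So $\xi_j=\lim(x_j-x_j')/\kappa$ for $\phi_\infty$, and the hypotheses of Lemma~\ref{le:lin}(ii) hold.

By \eqref{eq:flux}, $T(v_0)=\int_{\R^N}S(W^0)\nabla h_0$. By \eqref{eq:slab}, the region $|z|\ge D$ contributes at most $C_MD^Ne^{-4D/3}$ to this integral. This is $o(\kappa)$, since $\kappa\ge e^{-5D/4}$. On $\Omega_R\cap B_{\rho/4}$ we write
$$
S(u)-S(W^0)=\int_0^1S'\big(W^0+s(u-W^0)\big)(\kappa\phi-H)\,ds .
$$
By \eqref{eq:H}, \eqref{eq:slab} and $|z|+d\ge D$, the contribution of $H$ to $F_0-T(v_0)$ is at most $C_M\rho^Ne^{-4D/3}=o(\kappa)$. By dominated convergence, $(F_0-T(v_0))/\kappa$ tends to the flux of $\phi_\infty$ at $M\lambda/2$. Its length is less than $\varepsilon$, a contradiction.

\emph{Step 5: proof of (iv).}
Let $z_*\in\partial\Omega_R$ be within distance $1$ of the boundary point nearest to $x_j$, and let $z_1:=z_*+D\nu(z_*)$. Then $B_D(z_1)\subset\Omega_R$ and $|z_1-x_j|\le3$, so $u\ge c$ on $B_1(z_1)$. As $-\Delta u+u\ge0$, the maximum principle gives $u\ge c\,(\Phi(|z-z_1|)-\Phi(D))$ for $1\le|z-z_1|\le D$. Hence
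$$
|\nabla u(z_*)|\ge c|\Phi'(D)|\ge cD^{-N}e^{-D}.
$$
At $z_*$ the sum $\sum_{|i-j|\le D}\chi_i$ telescopes to $1$. Integration over $z_*$ gives (iv).
\end{proof}

\section{Proof of the main result}\label{sec3}

It remains to find a critical point of $J$ in $\mathcal A$. We let
$$
\varphi(s):=\big(4|s|/\delta^2-1\big)_+^3,\qquad\Psi(x):=\sum_j\varphi(\ell_j-\bar\ell),
$$
and we work in the compact set
$$
\mathcal B:=\{x\in\mathcal A:\ \Psi(x)\le1,\ J(x)\le MkE(\ell_*+\delta/2)\}.
$$
On $\mathcal B$ we have $|\ell_j-\bar\ell|\le\delta^2/2$, so equality never holds in \eqref{eq:con2}.

\subsection{A priori estimates for constrained critical points}
A constraint is \emph{active} at $x$ if it holds with equality there.

\begin{lemma}\label{le:key}
Let $x\in\mathcal B$ be a critical point of
$$
\frac{\alpha_0}MJ+\alpha_1k\bar\ell\pm\alpha_2\Psi+\frac12\sum_j\gamma_j|v_j-\bar v_j|^2-\frac1M\sum_j\gamma_j'\,d(x_j),
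$$
where $\pm$ is the sign of $E''(\lambda)$, and the multipliers $\alpha_0,\alpha_1,\alpha_2,\gamma_j,\gamma_j'$ are nonnegative and not all zero. Assume that each of $\alpha_1,\gamma_j,\gamma_j'$ vanishes unless the corresponding constraint in \eqref{eq:con} is active, and that $\alpha_2=0$ unless $\Psi(x)=1$. Then all multipliers except $\alpha_0$ vanish, and so $\nabla J(x)=0$.
\end{lemma}

\begin{proof}
Put
$$
t_j:=\alpha_0E'(\ell_j)+\alpha_1\pm\alpha_2\Big(\varphi'(\ell_j-\bar\ell)-\frac1k\sum_i\varphi'(\ell_i-\bar\ell)\Big),\qquad Z_j:=\gamma_j(v_j-\bar v_j),
$$
\begin{equation}\label{eq:Pj}
P_j:=t_j\tau_j+Z_j-\frac1m\sum_{i=0}^{m-1}Z_{j-i}+\alpha_0\big(F_j-T(v_j)\big).
\end{equation}
The mean $\bar t$ of the $t_j$ satisfies
\begin{equation}\label{eq:tbar}
c(\alpha_0+\alpha_1)\le\bar t\le C(\alpha_0+\alpha_1).
\end{equation}
Call $j$ a \emph{contact index} if $d(x_j)\le\rho$, and write $\nu_j:=\nu(x_j)$. By Proposition~\ref{prop:red}(iii), the hypothesis says that $P_{j-1}-P_j=\alpha_0b_j+\gamma_j'\nu_j$ for all $j$.

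Suppose that $\alpha_0$ and all $P_j$, $Z_j$ vanished. Then so would all $\gamma_j$, $\gamma_j'$ and $t_j$. Hence $\alpha_1=0$, and $\alpha_2=0$ because $\varphi'(\ell_j-\bar\ell)$ is not constant in $j$ when $\Psi=1$. This is excluded, so we may normalize the multipliers by
\begin{equation}\label{eq:norm}
\alpha_0+\max_j|P_j|+\max_j|Z_j|=1 .
\end{equation}
Then $|t_j|\le C$. With $\hat\beta_j:=\alpha_0\beta_j+\gamma_j'\ge0$ we have
\begin{equation}\label{eq:jump}
P_{j-1}-P_j=\hat\beta_j\nu_j+O(R^{-1/2}\hat\beta_j+R^{-3}),
\end{equation}
and $\hat\beta_j=0$ unless $j$ is a contact index. Since $|\nabla\nu|\le C/R$, there is $s_0>0$, depending only on $\Omega$, such that
\begin{equation}\label{eq:mono}
\frac12\sum_{i_1<i\le i_2}\hat\beta_i\le(P_{i_1}-P_{i_2})\cdot\nu_j+R^{-1}
\end{equation}
whenever $j$ is a contact index and $i_1\le j\le i_2\le i_1+s_0k$.

\emph{Step 1: the constraints on the directions are inactive.}
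Call an index \emph{good} if it satisfies the inequality in Lemma~\ref{le:chain}(i). At a good index $|v_j-\bar v_j|\le C\theta^2$, so $Z_j=0$. The average of the $Z_{j-i}$ in \eqref{eq:Pj} therefore has length at most $\theta^4k/m\le2\theta^2$. Since $\theta\le\varepsilon$ and $\kappa\le3\theta$,
\begin{equation}\label{eq:P1}
P_j=t_j\tau_j+Z_j+O(\varepsilon\theta)\ \text{ for all }j,\qquad P_j=t_j\omega_j+O(\varepsilon\theta)\ \text{ for good }j .
\end{equation}
Let $i_1<i_2\le i_1+sk$ be good indices, with $s\le s_0$. If a contact index $j$ lies between them, then $|P_{i_1}\cdot\nu_j|+|P_{i_2}\cdot\nu_j|\le C(s+\varepsilon\theta)$, by \eqref{eq:P1} and Lemma~\ref{le:chain}(iv). So in any case, by \eqref{eq:mono},
\begin{equation}\label{eq:local}
\sum_{i_1<i\le i_2}\hat\beta_i\le C(s+\varepsilon\theta).
\end{equation}
Consecutive good indices are at most $2\theta^4k$ apart. Covering the chain by a bounded number of intervals as above, we get
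\begin{equation}\label{eq:total}
\sum_j\hat\beta_j\le C .
\end{equation}
Applying \eqref{eq:local} to consecutive good indices, we see that the component of $P_j$ orthogonal to $\omega_j$ is $O(\varepsilon\theta)$ for every $j$. Consequently
\begin{align*}
P_j\cdot\omega_j-P_{j-1}\cdot\omega_{j-1}&=(P_j-P_{j-1})\cdot\omega_j+P_{j-1}\cdot(\omega_j-\omega_{j-1})\\
&=O(\theta^2\hat\beta_j+\varepsilon\theta/k+k^{-2}).
\end{align*}
By \eqref{eq:total}, $P_j\cdot\omega_j$ is constant up to $O(\varepsilon\theta)$. It equals $t_j+O(\varepsilon\theta)$ for all but $\theta^4k$ indices, so the constant can be taken to be $\bar t$. Thus
\begin{equation}\label{eq:P2}
P_j=\bar t\,\omega_j+O(\varepsilon\theta)=\bar t\,\bar v_j/\ell_*+O(\varepsilon\theta)\qquad\text{for all }j .
\end{equation}

Suppose that $|v_j-\bar v_j|=\theta$. The lengths of $v_j$ and $\bar v_j$ differ by $O(\theta^2)$. So the component $\bar v_j^\perp$ of $\bar v_j$ orthogonal to $\tau_j$ has length at least $\theta/2$. Projecting \eqref{eq:P1} and \eqref{eq:P2} onto $\tau_j^\perp$ gives
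$$
(\gamma_j+\bar t/\ell_*)\,|\bar v_j^\perp|\le C\varepsilon\theta,\qquad\text{so}\qquad\gamma_j+\bar t\le C\varepsilon .
$$
This holds for every such $j$. If there were one, \eqref{eq:tbar} and \eqref{eq:P2} would bound the left side of \eqref{eq:norm} by $C\varepsilon$, which is impossible for small $\varepsilon$. Hence all $\gamma_j$ vanish. Now \eqref{eq:tbar}, \eqref{eq:norm} and \eqref{eq:P2} give $\bar t\ge c$, and we conclude that
\begin{equation}\label{eq:P3}
P_j=t_j\tau_j+O(\varepsilon\kappa),\qquad c\le t_j\le C\qquad\text{for all }j .
\end{equation}

\emph{Step 2: the tension is almost constant.}
Let $j$ be a contact index and $l:=\lfloor\sqrt R\rfloor$. By Taylor's formula,
$$
0\le d(x_{j+l})\le\rho+M\sum_{j\le i<j+l}v_i\cdot\nu_j+C_M .
$$
So $\tau_i\cdot\nu_j\ge-R^{-1/3}\ge-\varepsilon\kappa$ for some $i\in[j,j+l)$. By \eqref{eq:mono} and \eqref{eq:P3},
$$
P_j\cdot\nu_j\ge P_i\cdot\nu_j-R^{-1}\ge-C\varepsilon\kappa .
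$$
In the same way, $d(x_{j-l})\ge0$ gives $P_{j-1}\cdot\nu_j\le C\varepsilon\kappa$. With \eqref{eq:jump}, these two inequalities yield
\begin{equation}\label{eq:tang}
|P_j\cdot\nu_j|+|\tau_j\cdot\nu_j|+\hat\beta_j\le C\varepsilon\kappa\qquad\text{at every contact index.}
\end{equation}
Hence $|P_{j-1}-P_j|\le C\varepsilon\kappa$ and $|P_{j-1}|^2-|P_j|^2=O(\varepsilon\kappa\hat\beta_j+R^{-3})$ for all $j$. By \eqref{eq:total} and \eqref{eq:P3},
\begin{equation}\label{eq:osc}
|\tau_j-\tau_{j-1}|\le C\varepsilon\kappa,\qquad|t_i-t_j|\le C\varepsilon\kappa\qquad\text{for all }i,j .
\end{equation}

\emph{Step 3: the constraints on the lengths are inactive.}
For small $\varepsilon$, the first bound in \eqref{eq:osc} and the definition of $\kappa$ give
\begin{equation}\label{eq:kappa}
\kappa\le2R^{-1/4}+2\max_{i,j}|\ell_i-\ell_j|\le3\delta^2 .
\end{equation}
By Proposition~\ref{prop:red}(ii) and the definition of $\mathcal B$, we have $E(\bar\ell)\le E(\ell_*+\delta/2)+C_M\delta^2$. Since $E'\ge c$, this gives $\bar\ell<\ell_*+\delta$. Thus $\alpha_1=0$, and $\alpha_0\ge c$ by \eqref{eq:tbar}.

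The functions $E'$ and $\pm\varphi'$ are monotone in the same sense, and $|E''|\ge c$. Therefore $|t_i-t_j|\ge c|\ell_i-\ell_j|$. By \eqref{eq:osc} and \eqref{eq:kappa},
$$
\kappa+\max_{i,j}|\ell_i-\ell_j|\le CR^{-1/4}.
$$
In particular $\Psi(x)=0$, so $\alpha_2=0$.

\emph{Step 4: the constraints on the distances are inactive.}
Suppose that $d(x_j)=D$. By \eqref{eq:tang} and Step 3, $|d(x_{i+1})-d(x_i)|\le C_MR^{-1/4}$ at every contact index $i$. So $d(x_i)\le D+1$ for $j\le i\le j+l$, where now $l:=\lfloor c_MR^{1/4}\rfloor$. We sum the inequality of Proposition~\ref{prop:red}(iv) over the nodes with index in $(j+D,j+l-D)$. This gives
$$
\sum_{j<i\le j+l}\hat\beta_i\ge\frac{c\,l}{D}\,e^{-(2+\eta)D}\ge\frac{c_M}D\,e^{-D}.
$$
On the other hand $|\nu_{j+l}-\nu_j|\le C_Ml/R$. By \eqref{eq:mono} and \eqref{eq:tang}, the same sum is at most $C_MR^{-1/4}=C_Me^{-(1+\eta)D}$. This is a contradiction for large $R$. Hence all $\gamma_j'$ vanish.
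\end{proof}

\subsection{A descent flow in the set of chains}
If $E''(\lambda)>0$, we minimize $J$. If $E''(\lambda)<0$, unequal spacing of the nodes lowers the energy, and we find a saddle point by Wa\.zewski's retraction method.

\begin{proposition}\label{prop:crit}
The function $J$ has a critical point in $\mathcal B$.
\end{proposition}

\begin{proof}
Push a loop of $\mathcal G$ slightly into $\Omega$ along the flow of a smooth inward vector field, and reparametrize it. This gives a noncontractible loop $\gamma$ in $\Omega$ with constant speed $|\gamma'|\in[1,1+\delta^2]$ and with $|\gamma''|\le C$. Let
$$
V:=\Big\{a\in\R^k:\sum_ja_j=0\Big\},\qquad Q:=\{a\in V:\max_j|a_j|\le\tfrac34\delta^2\},
$$
and for $a\in Q$ define the chain
$$
x_j(a):=R\,\gamma\Big(\frac MR\sum_{0\le i<j}(\ell_*+a_i)\Big).
$$
It satisfies
\begin{equation}\label{eq:test}
\ell_j-\bar\ell=|\gamma'|a_j+O(M/R),
\end{equation}
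as well as $\bar\ell\le\ell_*+C\delta^2$, $|v_j-\bar v_j|\le C\theta^2$ and $\kappa\le C\delta^2$. Its distance from $\partial\Omega_R$ is of order $R$. So $x(a)\in\mathcal A$, and by Proposition~\ref{prop:red}(ii),
$$
J(x(a))\le Mk\big(E(\ell_*)+C_M\delta^2\big)\le MkE(\ell_*+\delta/2).
$$
Thus $x(a)\in\mathcal B$ whenever $\Psi(x(a))\le1$. By \eqref{eq:test}, $\Psi(x(0))=0$, and $\Psi(x(a))>1$ on the boundary $\partial Q$ of $Q$ in $V$.

Assume that $E''(\lambda)>0$. A minimum point of $J$ on the nonempty compact set $\mathcal B$ is a local minimum point under the constraints \eqref{eq:con} and $\Psi\le1$. The Fritz John multiplier rule provides multipliers as in Lemma~\ref{le:key}. So $\nabla J$ vanishes there.

Now assume that $E''(\lambda)<0$, and suppose that $J$ has no critical point in $\mathcal B$. By Lemma~\ref{le:key}, no point of $\mathcal B$ admits multipliers as in that lemma. Recall Gordan's alternative: if no nontrivial nonnegative combination of finitely many linear forms vanishes, then all of them are negative on some vector. Hence at each $x\in\mathcal B$ there is a direction with the following properties: $J$ has negative derivative, the direction points strictly inwards for every active constraint in \eqref{eq:con}, and $\Psi$ has positive derivative if $\Psi(x)=1$. These conditions are open and convex. A partition of unity therefore gives a smooth vector field near $\mathcal B$ which satisfies them at every point of $\mathcal B$.

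An orbit starting in $\mathcal B$ stays there as long as $\Psi<1$, and meanwhile $J$ decreases at a rate bounded away from zero. So the orbit reaches $\{\Psi=1\}$ in finite time, and it does so transversally. The first point $\pi(x)$ at which this happens depends continuously on $x\in\mathcal B$, and $\pi(x)=x$ if $\Psi(x)=1$.

For $a\in Q$, let $\Theta(a)\in V$ be the vector $(\ell_j-\bar\ell)_j$ of the chain $\pi(x(a))$ if $\Psi(x(a))\le1$, and of the chain $x(a)$ otherwise. Then $\Theta:Q\to V\setminus\{0\}$ is continuous. By \eqref{eq:test}, its restriction to $\partial Q$ is linearly homotopic to the identity in $V\setminus\{0\}$. This contradicts Brouwer's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The set $\mathcal E_N$ defined in \eqref{eq:E} is finite by Proposition~\ref{prop:finite} below. Let $p\in[2^*,2_1^*)\setminus\mathcal E_N$. For large $R$ there are at least $c\delta R/M$ integers $k$ satisfying \eqref{eq:k}. For each of them, Propositions~\ref{prop:crit} and \ref{prop:red}(i) give a solution $u$ of \eqref{P}. It satisfies $u\le C_Me^{-\dist(\cdot,\Sigma)/2}$, where $\Sigma$ is the polygon of the chain. The length of $\Sigma$ is $Mk\bar\ell\le(1+\delta/\lambda)R$, which is at most $(1+\varrho)R$ if $\delta$ is small.

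It remains to see that $u$ determines $k$. Fix $\mathfrak m\in(0,\max W)$ such that $\{W\ge\mathfrak m\}$ lies within distance $\lambda/10$ of $\lambda\Z e_N$. If $\theta$ is small, Proposition~\ref{prop:red}(i) shows that $\{u>\mathfrak m\}$ contains the $Mk$ points $x_j+iv_j$, $0\le i<M$, and lies within distance $\lambda/8$ of them. By Lemma~\ref{le:chain}, these points are more than $\lambda/2$ apart. So $Mk$ is the largest number of points of $\{u>\mathfrak m\}$ with mutual distances at least $\lambda/2$. Hence different values of $k$ give different solutions. \qed

\section{The range of exponents}\label{sec4}

We first show that $\mathcal E_N$ is finite. The ground state $w$ is not explicit, so we estimate \eqref{eq:twist} with test functions for which all the integrals can be related to each other.

\begin{proposition}\label{prop:finite}
We have $\Lambda_2>0$ for all $q<q^*$ close to $q^*$, that is, for all large $q$ if $N=3$. Consequently $\mathcal E_N$ is finite.
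\end{proposition}

\begin{proof}
The second assertion follows from the first, because $\Lambda_2$ is analytic on $(1,q^*)$ and vanishes when $p\in\mathcal E_N$. To prove the first, let $\mathfrak h:=\psi/w$ and
$$
P:=\int w^{q+1}=\int w^{q+1}\mathfrak h^2,\qquad X:=\frac1P\int w^{q+1}\mathfrak h^4\ge1,\qquad
s:=\frac{\mu\int w^2\mathfrak h^4}{(q-1)PX}>0 .
$$
By the Pohozaev identity,
$$
\mathsf m:=\frac1P\int w^2=1-\frac{n(q-1)}{2(q+1)},
$$
which tends to $0$ as $q\to q^*$. The function $\mathfrak h$ solves
\begin{equation}\label{eq:h}
-\dv(w^2\nabla\mathfrak h)=\big((q-1)w^{q-1}-\mu\big)w^2\mathfrak h .
\end{equation}
As $|y|$ increases, the right side changes sign once, from positive to negative. Moreover $|y|^{n-1}w^2\mathfrak h'$ vanishes at $0$ and at infinity. So $\mathfrak h$ is radially decreasing, while $w^{1-q}$ is increasing. Chebyshev's integral inequality for the probability measure $w^{q+1}\mathfrak h^2\,dy/P$ gives $\int w^2\mathfrak h^4\le X\int\psi^2$, that is,
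\begin{equation}\label{eq:cheb}
\mu\int\psi^2\ge(q-1)sP .
\end{equation}

Recall that $g=q(q-1)w^q\mathfrak h^2$, and let $\phi:=w\mathfrak h^2$. Testing \eqref{eq:h} with $\mathfrak h^3$ gives $\int w^2|\nabla(\mathfrak h^2)|^2=\frac43(q-1)PX(1-s)$. Hence $s<1$ and
$$
\langle L\phi,\phi\rangle=(q-1)PX\,\frac{1-4s}3,\qquad\langle(L+4\mu)\phi,\phi\rangle=(q-1)PX\,\frac{1+8s}3 .
$$
Since $\langle g,\phi\rangle=q(q-1)PX$ and $L+4\mu>0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:t1}
\langle g,(L+4\mu)^{-1}g\rangle\ge q^2(q-1)P\,\frac{3X}{1+8s}.
\end{equation}

Next, $Lw=-(q-1)w^q$ and $L$ has only one negative eigenvalue. So the form of $L$ is nonnegative on the functions orthogonal to $w^q$. Applied to $\phi-w$, this gives
\begin{equation}\label{eq:X}
X(4s-1)\le3 .
\end{equation}
The function $Z:=y\cdot\nabla w+\frac n{q+1}w$ is also orthogonal to $w^q$. Since $L(y\cdot\nabla w)=2w^q-2w$,
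$$
\langle LZ,Z\rangle=-2\int wZ=2\mathsf m(1-\mathsf m)P .
$$
The virial identity for $\psi$ reads $\int g\,y\cdot\nabla w=-2\int|\nabla\psi|^2$, and $\int|\nabla\psi|^2=qP-(\mu+1)\int\psi^2$. With \eqref{eq:cheb} we obtain
$$
\langle g,Z\rangle=2(\mu+1)\int\psi^2-2q\mathsf mP\ge2P\big((q-1)s-q\mathsf m\big).
$$
Split $L^{-1}g$ into a multiple of $w$ and a function orthogonal to $w^q$, and apply the Cauchy--Schwarz inequality to the latter. This gives
\begin{equation}\label{eq:t2}
\langle g,L^{-1}g\rangle\ge\frac{\langle g,w\rangle^2}{\langle Lw,w\rangle}+\frac{\langle g,Z\rangle^2}{\langle LZ,Z\rangle}
\ge-q^2(q-1)P+\frac{2P\big((q-1)s-q\mathsf m\big)_+^2}{\mathsf m(1-\mathsf m)} .
\end{equation}
Finally $\int f'''(w)\psi^4=q(q-1)(q-2)PX$. Inserting this, \eqref{eq:t1} and \eqref{eq:t2} into \eqref{eq:twist}, we arrive at
\begin{equation}\label{eq:final}
\frac{8\Lambda_2\int\psi^2}{q^2(q-1)P}\ge\Big(1-\frac2q+\frac3{1+8s}\Big)X-2+\frac{4\big((q-1)s-q\mathsf m\big)_+^2}{q^2(q-1)\,\mathsf m(1-\mathsf m)} .
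\end{equation}

Let $N=3$, so that $\mathsf m=2/(q+1)$, and let $q\to\infty$. As $X\ge1$, the right side of \eqref{eq:final} is at least $\frac3{1+8s}+2s^2-1-o(1)$, uniformly in $s\in(0,1)$. Taking tangent lines at $s=3/8$, we see that
$$
\frac3{1+8s}+2s^2-1\ge\Big(\frac{21}{16}-\frac32s\Big)+\Big(\frac32s-\frac9{32}\Big)-1=\frac1{32}.
$$
Hence $\Lambda_2>0$ for large $q$.

Let $N\ge4$, and let $q$ be close to $q^*\in(1,\infty)$. The coefficient of $X$ in \eqref{eq:final} equals
$$
2-\frac2q+\frac{2(1-4s)}{1+8s}.
$$
There is $s_1>0$, independent of $q$, such that this exceeds $2$ for $s\le s_1$. In that case $\Lambda_2>0$. If $s\ge s_1$, the first term on the right of \eqref{eq:final} is at least $-6$, by \eqref{eq:X}. The last term tends to infinity uniformly as $\mathsf m\to0$. So $\Lambda_2>0$ in this case too.
\end{proof}

We conclude with the sharpness of the upper bound. The vector field below is the one used by Passaseo \cite{Pa} for the pure power equation.

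\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $s:=|z'|$ and $Y(z):=\big(\frac12(1-s^{-2})z',z''\big)$. In $\Omega$ we have $1<s<3$ and $\dv Y=N-1$, and the symmetric matrix $\nabla Y$ has eigenvalues at most $1$. On $\partial\Omega$ the outer normal component of $Y$ is
$$
\frac{s^2-1}{2s}(s-2)+1-(s-2)^2=\frac{s-1}{2s}(5s-s^2-2)\ge0 .
$$
The field $Y_R:=RY(\cdot/R)$ has the same properties in $\Omega_R$. Let $u$ solve \eqref{P}. Then $\dv S(u)=0$ and $\int u^p=\int(|\nabla u|^2+u^2)$, so
\begin{align*}
0\ge\frac12\int_{\partial\Omega_R}|\nabla u|^2\,Y_R\cdot\nu&=\int_{\Omega_R}S(u):\nabla Y_R\\
&\ge(N-1)\Big(\frac12-\frac1p\Big)\int_{\Omega_R}(|\nabla u|^2+u^2)-\int_{\Omega_R}|\nabla u|^2,
\end{align*}
where $\nu$ is the inner normal. Since $p\ge2_1^*$, we have $(N-1)(\frac12-\frac1p)\ge1$. The right side is then at least $\int u^2>0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

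\bibitem{ABIK} T. Akahori, Y. Bahri, S. Ibrahim, H. Kikuchi, Pitchfork bifurcation at line solitons for nonlinear Schr\"odinger equations on the product space $\R\times\mathbb T$, arXiv:2103.05887.

\bibitem{ABB} S. B. Alexander, I. D. Berg, R. L. Bishop, The Riemannian obstacle problem, \emph{Illinois J. Math.} 31 (1987), 167--184.

\bibitem{AMN} A. Ambrosetti, A. Malchiodi, W.-M. Ni, Singularly perturbed elliptic equations with symmetry: existence of solutions concentrating on spheres. II, \emph{Indiana Univ. Math. J.} 53 (2004), 297--329.

\bibitem{BC} A. Bahri, J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain, \emph{Comm. Pure Appl. Math.} 41 (1988), 253--294.

\bibitem{BeCe} V. Benci, G. Cerami, The effect of the domain topology on the number of positive solutions of nonlinear elliptic problems, \emph{Arch. Rational Mech. Anal.} 114 (1991), 79--93.

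\bibitem{BCNW} A. Boscaggin, F. Colasuonno, B. Noris, T. Weth, A supercritical elliptic equation in the annulus, \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 40 (2023), 157--183.

\bibitem{Br} H. Brezis, Elliptic equations with limiting Sobolev exponents---the impact of topology, \emph{Comm. Pure Appl. Math.} 39 (1986), S17--S39.

\bibitem{BKP} J. Byeon, S. Kim, A. Pistoia, Existence of clustering high dimensional bump solutions of superlinear elliptic problems on expanding annuli, \emph{J. Funct. Anal.} 265 (2013), 1955--1980.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, \emph{SIAM J. Math. Anal.} 39 (2007), 1070--1111.

\bibitem{CM} C. Cowan, A. Moameni, Supercritical elliptic problems on nonradial domains via a nonsmooth variational approach, arXiv:2104.11286.

\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, Bifurcation from simple eigenvalues, \emph{J. Funct. Anal.} 8 (1971), 321--340.

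\bibitem{Da} E. N. Dancer, New solutions of equations on $\R^n$, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 30 (2001), 535--563.

\bibitem{DY} E. N. Dancer, S. Yan, A new type of concentration solutions for a singularly perturbed elliptic problem, \emph{Trans. Amer. Math. Soc.} 359 (2007), 1765--1790.

\bibitem{dPFM} M. del Pino, P. Felmer, M. Musso, Two-bubble solutions in the super-critical Bahri--Coron's problem, \emph{Calc. Var. Partial Differential Equations} 16 (2003), 113--145.

\bibitem{dPKW} M. del Pino, M. Kowalczyk, J. Wei, Concentration on curves for nonlinear Schr\"odinger equations, \emph{Comm. Pure Appl. Math.} 60 (2007), 113--146.

\bibitem{dPMP} M. del Pino, M. Musso, F. Pacard, Bubbling along boundary geodesics near the second critical exponent, \emph{J. Eur. Math. Soc.} 12 (2010), 1553--1605.

\bibitem{dPW} M. del Pino, J. Wei, Supercritical elliptic problems in domains with small holes, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 24 (2007), 507--520.

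\bibitem{DWY} L. Duan, S. Wei, J. Yang, Solutions with one dimensional concentration for a two dimensional Gross--Pitaevskii model with general potential, arXiv:2602.20554.

\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$, in \emph{Mathematical Analysis and Applications, Part A}, Academic Press, 1981, 369--402.

\bibitem{KKS} N. Korevaar, R. Kusner, B. Solomon, The structure of complete embedded surfaces with constant mean curvature, \emph{J. Differential Geom.} 30 (1989), 465--503.

\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, \emph{Arch. Rational Mech. Anal.} 105 (1989), 243--266.

\bibitem{MM} F. Mahmoudi, A. Malchiodi, Concentration on minimal submanifolds for a singularly perturbed Neumann problem, \emph{Adv. Math.} 209 (2007), 460--525.

\bibitem{Ma} A. Malchiodi, Some new entire solutions of semilinear elliptic equations on $\R^n$, \emph{Adv. Math.} 221 (2009), 1843--1909.

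\bibitem{MPU} R. Mazzeo, D. Pollack, K. Uhlenbeck, Moduli spaces of singular Yamabe metrics, \emph{J. Amer. Math. Soc.} 9 (1996), 303--344.

\bibitem{PPS} F. Pacard, F. Pacella, B. Sciunzi, Solutions of semilinear elliptic equations in tubes, \emph{J. Geom. Anal.} 24 (2014), 445--471.

\bibitem{Pa} D. Passaseo, Nonexistence results for elliptic problems with supercritical nonlinearity in nontrivial domains, \emph{J. Funct. Anal.} 114 (1993), 97--105.

\end{thebibliography}

\end{document}
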